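\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Santal\'o point for spherical sets without orthogonal pairs, and the double cap conjecture in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Witsenhausen asked how large a measurable subset of the sphere $\s^{n-1}$ can be if it contains no two orthogonal vectors. Kalai conjectured that two opposite caps of radius $\pi/4$ are optimal. We prove this conjecture, with uniqueness, in all sufficiently large dimensions. Our approach is inspired by the centering method of Cordero-Erausquin, Fradelizi and Langharst for the Laplace transform. We first show that an asymptotic Blaschke-Santal\'o inequality survives when a single value of the scalar product is forbidden. We then place the pole of the sphere at a Santal\'o point of the set, and use the resulting gain to remove all error terms. Applications to Borsuk's problem and to sets avoiding the unit distance are given.
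\end{abstract}

{\footnotesize\noindent Keywords: double cap conjecture, Blaschke-Santal\'o inequality, Santal\'o point, entropy, forbidden distances.\\
Mathematics Subject Classification 2020 - Primary: 52C10 and 52A40. Secondary: 05D05.}

\section{Introduction and main results}

This paper is about the set of scalar products
$$A\cdot B:=\{x\cdot y\;;\;x\in A,\ y\in B\}$$
of two subsets of $\R^n$, and about how large $A$ and $B$ can be when it misses a given value. We write $\sigma$ for the uniform probability measure on a sphere of any dimension, and we set
$$\rho(A):=\sigma(A)^{1/n},\qquad A\subset\s^{n-1}.$$
For $p\in\s^{n-1}$, the \emph{double cap}
$$D_p:=\{x\in\s^{n-1}\;;\;|x\cdot p|>1/\sqrt2\}$$
contains no pair of orthogonal vectors, and its measure is $2^{-n/2}e^{o(n)}$. Here is our main result.

\begin{thm}[Double cap conjecture in high dimension]\label{t:cap}
There exists $n_0$ such that, for $n\ge n_0$, every measurable set $A\subset\s^{n-1}$ with $0\notin A\cdot A$ satisfies
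$$\sigma(A)\le\sigma(D_p).$$
Equality holds only if $A$ coincides with a double cap up to a null set.
\end{thm}

The problem goes back to Witsenhausen~\cite{Wit}, who observed in 1974 that $\sigma(A)\le1/n$. Frankl and Wilson~\cite{FW} proved exponential decay by the linear algebra method, and Raigorodskii~\cite{Rai} improved the rate. These bounds are exponentially larger than $2^{-n/2}$. The optimality of the double cap in every dimension was conjectured by Kalai, see~\cite{Kal}. For bounds in small dimensions we refer to~\cite{DP,DOV}, and for related results on large subsets of the sphere to~\cite{FR,KR,GL}. To our knowledge, the conjecture was not known in any dimension $n\ge3$, and the exponential rate was not known either. We do not estimate $n_0$, and the conjecture remains open for $3\le n<n_0$.

Let us explain how convex geometry enters. The Blaschke-Santal\'o inequality~\cite{San} states that every convex body $C\subset\R^m$ has an interior point $z$, its Santal\'o point, such that
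\begin{equation}\label{eq:BS}
\vol(C)\,\vol((C-z)^\circ)\le\vol(B_2^m)^2,
\end{equation}
where $C^\circ=\{y\;;\;x\cdot y\le1,\ \forall x\in C\}$. It thus bounds the volumes of two sets whose scalar products miss a \emph{half-line}, provided they are suitably centered.

Nakamura and Tsuji~\cite{NT} derived the functional form of~\eqref{eq:BS} for even functions from a Laplace transform inequality, proved by heat flow. Cordero-Erausquin, Fradelizi and Langharst~\cite{CFL} removed the symmetry assumption, and we borrow two ideas from their work. First, when a second order inequality is tested on the coordinate functions and summed, the only term left over involves a barycenter. Second, this term can be cancelled by minimizing an auxiliary integral over all centers, and centering improves the exponent in reverse hypercontractivity by a factor of two. We shall see that both ideas apply when there is no polarity at all, and only one scalar product is forbidden.

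The first step is to replace the half-line by a short interval. For $A\subset B_2^d$ put $r(A)=\sqrt{d/(2\pi e)}\,\vol(A)^{1/d}$, which is the volume radius of $A$ up to a factor $1+o(1)$.

\begin{thm}[Santal\'o inequality across a gap]\label{t:gap}
Let $\theta\in(0,1/2)$ and $d\ge d_0(\theta)$. Let $A,B\subset B_2^d$ be compact sets of positive volume and let $t\in\R$ be such that
$$|x\cdot y-t|\ge d^{-1/10},\qquad\forall x\in A,\ y\in B.$$
If $X$ and $Y$ are independent and uniform on $A$ and $B$, then
$$r(A)\,r(B)\le\big(\E(X\cdot Y-t)^2\big)^{1/2}+9\theta.$$
\end{thm}

Next, the interval can be shrunk to a point.

\begin{thm}[One missing value]\label{t:one}
There is a sequence $\eps_n\to0$ with the following property. If $A,B\subset\s^{n-1}$ are Borel sets and $t\notin A\cdot B$, then there exist $p\in\s^{n-1}$ and $h\in[0,1]$ such that
$$\sigma(B\cap\{y\cdot p\ge h\})\ge e^{-\eps_nn}\sigma(B)
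\quad\text{and}\quad
\rho(A)\rho(B)\le|t|+h\sqrt{1-\rho(A)^2}+\eps_n .$$
\end{thm}

Combining this with the standard estimate
\begin{equation}\label{eq:caps}
\sigma(\{y\in\s^{n-1}\;;\;y\cdot p\ge h\})\le(1-h^2)^{(n-1)/2},\qquad h\in[0,1],
\end{equation}
we find $h^2\le1-\rho(B)^2+o(1)$, and hence the following statement.

\begin{cor}\label{c:two}
If $A,B\subset\s^{n-1}$ are Borel sets and $t\notin A\cdot B$, then
$$\rho(A)\rho(B)\le|t|+\sqrt{(1-\rho(A)^2)(1-\rho(B)^2)}+o(1),$$
where the error term depends only on $n$.
\end{cor}

This is sharp. Two concentric open caps of radii $\alpha,\beta\le\pi/2$, with $\alpha+\beta\ge\pi/2$, miss the value $\cos(\alpha+\beta)$, and they give equality in the limit. Taking $A=B$ and $t=0$ already yields $\sigma(A)\le2^{-n/2}e^{o(n)}$. To remove the factor $e^{o(n)}$, we shall use Corollary~\ref{c:two} at all small scales, together with~\eqref{eq:BS}.

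We end with two consequences, which follow from Theorem~\ref{t:cap} by known arguments. Let $b(d)$ be the least number of parts of smaller diameter into which every bounded subset of $\R^d$ can be divided. Let $m_1(\R^n)$ be the supremum of the upper densities of measurable sets with no two points at distance one.

\begin{cor}\label{c:app}
We have $b(d)\ge(2^{1/\sqrt2}-o(1))^{\sqrt d}$ and $m_1(\R^n)\le(\sqrt2-o(1))^{-n}$.
\end{cor}

Here $2^{1/\sqrt2}=1.632\ldots$ The best earlier bases that we know of are $1.2255$ for the first problem~\cite{KK,Rai} and $1.268$ for the second~\cite{BPT}.

\medskip
The paper is arranged in the following way.
\begin{itemize}
\item Section~\ref{sec:gap} proves Theorem~\ref{t:gap} by a second variation argument.
\item Section~\ref{sec:open} turns a missing value into a gap, at the cost of a few coordinates, and proves Theorem~\ref{t:one}.
\item Section~\ref{sec:cap} introduces the Santal\'o point of a spherical set and proves Theorem~\ref{t:cap}.
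\item Section~\ref{sec:app} contains the proof of Corollary~\ref{c:app} and some questions.
\end{itemize}
Throughout, $C$ denotes an absolute constant that may change from line to line. Terms written $o(1)$ tend to $0$ with the dimension, uniformly over the sets under consideration.

\section{Second variation and proof of Theorem~\ref{t:gap}}\label{sec:gap}

Rather than running a flow as in~\cite{NT,CFL}, we perform one infinitesimal step at an extremal pair of measures. The step is a linear tilt normalized by the covariance matrix, as in Eldan's stochastic localization~\cite{Eld}. For entropic and stochastic approaches to~\eqref{eq:BS} itself, see~\cite{Fat,CFM}.

For a probability measure $\mu$ on $B_2^d$, let $H(\mu)$ be its differential entropy, equal to $-\infty$ if $\mu$ has no density. Put $r(\mu)=\sqrt{d/(2\pi e)}\,e^{H(\mu)/d}$, so that $r(\mu)=r(A)$ when $\mu$ is uniform on $A$. Since Gaussian measures maximize entropy, we have
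\begin{equation}\label{eq:maxent}
r(\mu)^2\le d\,(\det M)^{1/d}\le\tr M\le1,
\end{equation}
where $M$ is either the covariance matrix or the second moment matrix of $\mu$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Hilbert-Schmidt norm and scalar product.

\subsection{An extremal pair of measures}

If $\mu$ has barycenter $a$ and covariance matrix $\Sigma$, set
$$N(\mu)=\sqrt{d^{-1}+\|\Sigma\|^2},\qquad G(\mu)=2|a|^2+N(\mu)\in[0,4].$$
For probability measures $\mu$ on $A$ and $\nu$ on $B$, let $X\sim\mu$ and $Y\sim\nu$ be independent, and define
\begin{gather*}
P=r(\mu)r(\nu),\qquad\Delta=\big(\E(X\cdot Y-t)^2\big)^{1/2},\\
\mathcal F(\mu,\nu)=(1-\theta)P-\Delta+\theta\,(G(\mu)+G(\nu)).
\end{gather*}
Entropy is weakly upper semi-continuous on a compact set, so $\mathcal F$ attains its maximum. It is enough to prove that $\max\mathcal F\le8\theta$, because this inequality, evaluated at the uniform measures, gives the theorem.

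Assume the contrary, and fix a maximizer $(\mu,\nu)$. Then
\begin{equation}\label{eq:Plarge}
P>\Delta\ge d^{-1/10}.
\end{equation}
In particular both entropies are finite. Denote the barycenters by $a,b$ and the covariance matrices, which are invertible, by $\Sigma,\Sigma'$. Put $\bar X=X-a$ and $\bar Y=Y-b$. For bounded functions $f=f(X)$ and $g=g(Y)$ of mean zero, let
$$u=\E f\bar X,\qquad S=\E f\bar X\bar X^{T},\qquad v=\E g\bar Y,\qquad S'=\E g\bar Y\bar Y^{T}.$$

\begin{fact}\label{f:second}
For all such $f$ and $g$,
\begin{equation}\label{eq:second}
\theta\Big(2|u|^2+\frac{\|S\|^2}{d\,N(\mu)^3}\Big)\le(1-\theta)\frac Pd\,(\E f^2+\E g^2)+\frac1\Delta\,\E\big[(X\cdot Y-t)^2fg\big].
\end{equation}
\end{fact}

\begin{proof}
We differentiate twice at $s=0$ along $\mu_s=(1+sf)\mu$ and $\nu_s=(1+sg)\nu$. We have $H(\mu_s)''=-\E f^2$, and likewise for $\nu_s$. By convexity of the exponential, $P''\ge-\frac Pd(\E f^2+\E g^2)$. By concavity of the square root,
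$$\Delta''\le\frac{(\Delta^2)''}{2\Delta}=\frac1\Delta\,\E\big[(X\cdot Y-t)^2fg\big].$$
The measure $\mu_s$ has barycenter $a+su$ and covariance matrix $\Sigma+sS-s^2uu^T$. Hence, with $N=N(\mu)$,
$$G(\mu_s)''=4|u|^2+\frac{\|S\|^2-2\,\Sigma u\cdot u}{N}-\frac{\langle\Sigma,S\rangle^2}{N^3}\ge2|u|^2+\frac{\|S\|^2}{dN^3}.$$
In the same way $G(\nu_s)''\ge0$. It remains to write that $\mathcal F''\le0$.
\end{proof}

The term $G$ was included in $\mathcal F$ in order to obtain the following bounds.

\begin{fact}\label{f:moments}
All eigenvalues of $\Sigma$ are at most $1/(2\theta d)$, and $\|S\|^2\le\theta^{-5/2}d^{-3/2}\,\E f^2$ for every $f$. The same holds for $\Sigma'$ and $S'$.
\end{fact}

\begin{proof}
Take $g=0$ in~\eqref{eq:second}, so that the right-hand side is at most $\E f^2/d$. If $w$ is a unit eigenvector of $\Sigma$ with eigenvalue $\lambda$, the choice $f=\bar X\cdot w$ gives $2\theta\lambda^2\le\lambda/d$. As $\tr\Sigma\le1$, it follows that $N(\mu)^2\le1/d+1/(2\theta d)\le1/(\theta d)$. For a general $f$ we then get $\|S\|^2\le N(\mu)^3\,\E f^2/\theta$, as claimed. The roles of $\mu$ and $\nu$ are symmetric.
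\end{proof}

\subsection{Testing on linear functions}

In this subsection, implicit constants depend on $\theta$. Put $q=a\cdot b-t$, so that
$$X\cdot Y-t=q+b\cdot\bar X+a\cdot\bar Y+\bar X\cdot\bar Y.$$
By Fact~\ref{f:moments}, the barycenters account for almost all of $\Delta$:
\begin{equation}\label{eq:Dq}
\Delta^2=q^2+\Sigma b\cdot b+\Sigma'a\cdot a+\tr(\Sigma\Sigma')=q^2+O(1/d).
\end{equation}
In the expansion of the square, the terms that depend on only one of $X$, $Y$ are orthogonal to $fg$. Therefore
\begin{equation}\label{eq:expand}
\E\big[(X\cdot Y-t)^2fg\big]=2q\,u\cdot v+2(b\cdot u)(a\cdot v)+2\,Sb\cdot v+2\,S'a\cdot u+\langle S,S'\rangle .
\end{equation}
For $i=1,\dots,d$, take
$$f_i=(\Sigma^{-1/2}\bar X)_i,\qquad g_i=\pm(\Sigma'^{-1/2}\bar Y)_i,$$
with the sign opposite to that of $q$. Then $\E f_i^2=\E g_i^2=1$, $u_i=\Sigma^{1/2}e_i$ and $v_i=\pm\Sigma'^{1/2}e_i$. The sums $\sum|u_i|^2$ and $\sum|v_i|^2$ are at most $1$. By Fact~\ref{f:moments}, the sums $\sum(b\cdot u_i)^2$ and $\sum(a\cdot v_i)^2$ are $O(1/d)$, while $\sum\|S_i\|^2$ and $\sum\|S_i'\|^2$ are $O(d^{-1/2})$. By the Cauchy-Schwarz inequality, the last four terms of~\eqref{eq:expand} thus sum over $i$ to $O(d^{-1/4})$.

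Summing~\eqref{eq:second} over $i$, we obtain
$$|q|\,\tr(\Sigma^{1/2}\Sigma'^{1/2})\le(1-\theta)P\Delta+O(d^{-1/4}).$$
The arithmetic-geometric mean inequality and~\eqref{eq:maxent} give
$$\tr(\Sigma^{1/2}\Sigma'^{1/2})\ge d\,(\det\Sigma\,\det\Sigma')^{1/(2d)}\ge P,$$
and $|q|\ge\Delta-O(d^{-1/2})$ by~\eqref{eq:Dq}. Hence $\theta P\Delta=O(d^{-1/4})$. But $P\Delta\ge d^{-1/5}$ by~\eqref{eq:Plarge}, which is a contradiction for large $d$. Theorem~\ref{t:gap} is proved.\qed

\section{From a missing value to a gap}\label{sec:open}

We now remove small blocks of coordinates one at a time, taking a section of $A$ and a projection of $B$. At each step, either the sets become much larger, or the forbidden interval becomes longer. A dichotomy of this kind was introduced by Frankl and Rödl~\cite{FR} on the discrete cube.

\subsection{A fact on projections}

The next fact is a variant of Kaufman's Fourier argument for Marstrand's projection theorem~\cite{Kau}. It is important that the function $c$ in it is arbitrary.

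\begin{fact}\label{f:fourier}
Let $K\ge1$, $T=100K^2$ and $k\ge k_0(K)$. Let $F\subset\R^k$ be a bounded Borel set with $\vol(F)\ge K^{-k}$, and let $c:F\to\R$ be a Borel function. For $a\in\R^k$, set
$$\psi_a(\xi)=\frac1{\vol(F)}\int_Fe^{i\xi(c(v)-a\cdot v)}\,dv,$$
and call $a$ \emph{exceptional} if $\int_{|\xi|>T}|\psi_a|>e^{-k}$. Then:
\begin{enumerate}
\item The exceptional vectors form a set of volume at most $K^{-k}/8$.
\item If $a$ is not exceptional and the values $c(v)-a\cdot v$, $v\in F$, lie in an interval of length $e^k/10$, then they are dense in some interval of length $1/T$.
\end{enumerate}
\end{fact}

\begin{proof}
By Plancherel's theorem, $\int|\psi_a(\xi)|^2da=(2\pi/|\xi|)^k/\vol(F)$. Thus, for $k\ge7$,
$$\int\Big(\int_{|\xi|>T}|\psi_a|\Big)^2da\le\frac2T\int_{|\xi|>T}\xi^2\int|\psi_a(\xi)|^2\,da\,d\xi\le T^2\Big(\frac{2\pi K}T\Big)^k.$$
By Markov's inequality, the exceptional set has volume at most $T^2(2\pi e^2/100)^kK^{-k}$. The first claim follows, since $2\pi e^2<100$.

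In the second claim, for $v$ uniform on $F$, the variable $c(v)-a\cdot v$ has a continuous density $f$, whose maximum $M$ is at least $10e^{-k}$. Write $f=f_0+f_1$, where the Fourier transform of $f_0$ is supported in $[-T,T]$ and $\|f_1\|_\infty\le e^{-k}$. Bernstein's inequality gives $\|f_0'\|_\infty\le T(M+e^{-k})$. Within distance $1/(2T)$ of a maximum point of $f$, we therefore have $f\ge M/2-\frac52e^{-k}>0$.
\end{proof}

\subsection{Opening the gap}

\begin{prop}\label{p:open}
Let $\zeta\in(0,1/10)$ and $n\ge n_0(\zeta)$. Let $A,B\subset\s^{n-1}$ be Borel sets with $\rho(A),\rho(B)\ge\zeta$, and let $t\in[-1,1]$ with $t\notin A\cdot B$. Then there exist a subspace $E$ of dimension $d\ge(1-2\zeta)n$, compact subsets $A',B'$ of its unit ball having positive volume, and $t'$ with $|t'-t|\le C\zeta$, such that:
\begin{enumerate}
\item[(a)] $|x\cdot y-t'|\ge d^{-1/10}$ for all $x\in A'$ and $y\in B'$.
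\item[(b)] $r(A')\ge\rho(A)-C\zeta$ and $r(B')\ge\rho(B)-C\zeta$.
\item[(c)] For every Borel set $S\subset B'$, with $P_E$ the orthogonal projection onto $E$,
$$\sigma(\{y\in B\;;\;P_Ey\in S\})\ge e^{-\zeta n}\,\sigma(B)\,\frac{\vol(S)}{\vol(B')}.$$
\end{enumerate}
\end{prop}

\begin{proof}
We dilate the sphere to radius $\sqrt n$, so that the missing value is $tn$. Put $k=\lceil\log^2n\rceil$ and $J=\lfloor\zeta n/k\rfloor$. Choose at random an orthogonal decomposition
$$\R^n=V_0\oplus V_1\oplus\dots\oplus V_J\oplus E,\qquad\dim V_0=2,\quad\dim V_j=k\ \ (j\ge1).$$
A given point of the sphere satisfies $|P_{V_j}x|^2\le2k$ for all $j$ with probability $1-o(1)$, by the usual chi-square tail bound. So we can fix a decomposition, and compact sets $\tilde A\subset A$ and $B_0\subset B$ of at least half the measure, all of whose points have this property.

We record two volume bounds. The ball of radius $\sqrt{2k}$ in $V_j$ has volume at most $6^k$. The ball of radius $\sqrt n$ in any dimension up to $n$ has volume at most $(2\pi e)^{n/2}$.

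\emph{Initialization.} Let $A_0=\{\ell x\;;\;x\in\tilde A,\ 1-1/n\le\ell\le1\}$ and $\phi_0(\ell x)=-\ell tn$. Then $x\cdot y+\phi_0(x)\neq0$ on $A_0\times B_0$. By Archimedes' theorem, $\sigma$ is the product of the uniform measure on $\sqrt nB_2^{n-2}\subset V_0^\perp$ with the uniform probability on the angle in $V_0$. We regard this angle as the $V_0$-coordinate of a point of $B_0$, and accordingly set $\vol(B_0)=\sigma(B_0)\vol(\sqrt nB_2^{n-2})$. Then
\begin{equation}\label{eq:init}
\vol(A_0)\ge\sigma(A)(2\pi e)^{n/2}e^{-o(n)},\qquad\vol(B_0)\ge\sigma(B)(2\pi e)^{n/2}e^{-o(n)}.
\end{equation}

For $j=0,\dots,J+1$ we construct Borel sets $A_j,B_j\subset V_j\oplus\dots\oplus V_J\oplus E$, a function $\phi_j$ on $A_j$ with $|\phi_j+tn|\le1$, and a number $L_j>0$, with the following property.
\begin{itemize}
\item[$(\ast)$] For every $y\in B_j$ there is $c\in[-2kj,2kj]$ such that $x\cdot y+\phi_j(x)\notin(c,c+L_j)$ for all $x\in A_j$.
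\end{itemize}
By compactness, $(\ast)$ holds for $j=0$ with some $L_0\in(0,1]$. The admissible pairs $(y,c)$ form a closed set, so the least admissible $c=c(y)$ is a Borel function of $y$.

\emph{One step.} Fix a large constant $K=K(\zeta)$, and let $T=100K^2$. Write $x=(a,x')$ and $y=(v,y')$, where $a$ and $v$ are the components in $V_j$. Let $\pi$ be the density of $a$ when $x$ is uniform on $A_j$, and let $F_{y'}$ be the fiber of $B_j$ over $y'$.

The fibers have volume at most $6^k$. Those of volume less than $\frac12\vol(B_j)(2\pi e)^{-n/2}$ carry at most half of $B_j$. We will see in~\eqref{eq:loss} that $\vol(B_j)\ge e^{-O(n)}$, so the remaining fibers fall into $O(n)$ dyadic classes. Hence there is $\lambda\le6^k$ such that
$$B^\star:=\{y'\;;\;\lambda\le\vol(F_{y'})<2\lambda\}\quad\text{satisfies}\quad\vol(B^\star)\ge\frac{2\vol(B_j)}{n^2\lambda}.$$
We shall select a vector $a$ and a set $B_{j+1}\subset B^\star$ with $\vol(B_{j+1})\ge\frac12\vol(B^\star)$, and put
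$$A_{j+1}=\{x'\;;\;(a,x')\in A_j\},\qquad\phi_{j+1}(x')=\phi_j(a,x').$$
For $y'\in B^\star$, the function $x'\mapsto x'\cdot y'+\phi_{j+1}(x')$ on $A_{j+1}$ then avoids each of the intervals
\begin{equation}\label{eq:intervals}
c(v,y')-a\cdot v+(0,L_j),\qquad v\in F_{y'}.
\end{equation}
Since $|a\cdot v|\le2k$, property $(\ast)$ persists with $L_{j+1}=L_j$. Note also that a random vector $a$ of density $\pi$ satisfies $\pi(a)\ge6^{-k}/2$ with probability at least $1/2$. We use the first of the following rules that applies.
\begin{enumerate}
\item[(i)] If $\pi(a)\ge K^k$ for some $a$, take this $a$ and $B_{j+1}=B^\star$.
\item[(ii)] If $j=0$ or $\lambda\le K^{-k}$, take any $a$ with $\pi(a)\ge6^{-k}/2$, and $B_{j+1}=B^\star$.
\item[(iii)] Otherwise, apply Fact~\ref{f:fourier} to $F_{y'}$ and $c(\cdot,y')$. As $\pi\le K^k$, a random $a$ is exceptional for a given $y'\in B^\star$ with probability at most $1/8$. So it is exceptional for more than half of $B^\star$ with probability at most $1/4$. Take an $a$ outside this event with $\pi(a)\ge6^{-k}/2$, and let $B_{j+1}$ consist of those $y'$ for which $a$ is not exceptional.
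\end{enumerate}
In case (iii), the left endpoints in~\eqref{eq:intervals} lie in an interval of length $n\le e^k/10$, so they are dense in an interval of length $1/T$. Thus $(\ast)$ holds with $L_{j+1}=L_j+1/T$, and we make this choice.

In all cases, for large $n$,
\begin{equation}\label{eq:loss}
\vol(A_{j+1})\ge7^{-k}\vol(A_j),\qquad\vol(B_{j+1})\ge\frac{\vol(B_j)}{n^2\lambda}\ge7^{-k}\vol(B_j).
\end{equation}
Moreover, for every Borel set $S\subset B_{j+1}$,
\begin{equation}\label{eq:lift}
\frac{\vol(\{y\in B_j\;;\;y'\in S\})}{\vol(B_j)}\ge\frac{\lambda\vol(S)}{\vol(B_j)}\ge\frac1{n^2}\,\frac{\vol(S)}{\vol(B_{j+1})}.
\end{equation}

\emph{Counting the steps.} A step of type (i) or (ii) with $j\ge1$ multiplies $\vol(A_j)\vol(B_j)$ by at least $(K/7)^k$. No step divides this product by more than $49^k$. The product is initially at least $\zeta^{2n}(2\pi e)^ne^{-o(n)}$, and it never exceeds $(2\pi e)^n$. Since $kJ\sim\zeta n$, we can choose $K=K(\zeta)$ so large that at least $J/2$ steps are of type (iii). Consequently $L:=L_{J+1}$ satisfies $n/\log^3n\le L\le J+1$.

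Finally, on a proportion at least $1/n$ of $B_{J+1}$, the function $c(y)$ lies in a fixed interval $[c_0,c_0+1]$. For such $y$ and for $x\in A_{J+1}$,
$$x\cdot y\notin(tn+c_0+2,\ tn+c_0+L-1).$$
Take compact subsets of these two sets with at least half of their volumes, and divide them by $\sqrt n$. This defines $A'$ and $B'$, and (a) holds with $t'=t+(c_0+L/2)/n$. Property (b) follows from~\eqref{eq:init} and~\eqref{eq:loss}, using $\rho^{1+u}\ge\rho-u$ for $\rho\in[0,1]$ and $u\ge0$. Property (c) follows by iterating~\eqref{eq:lift}, because $n^{2(J+1)}=e^{o(n)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:one}}

Fix $\zeta\in(0,1/10)$. It suffices to prove the theorem for large $n$ with $C\sqrt\zeta$ in place of $\eps_n$. If $|t|>1$, or if $\rho(A)$ or $\rho(B)$ is less than $\zeta$, we take $h=0$ and a hemisphere containing half of $B$.

Otherwise, apply Proposition~\ref{p:open}, and then Theorem~\ref{t:gap} with $\theta=\zeta$. Let $X,Y$ be independent and uniform on $A',B'$, with second moment matrices $M,M'$. Since $\E(X\cdot Y)^2=\tr(MM')$, we get
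$$\rho(A)\rho(B)\le|t|+\sqrt{\tr(MM')}+C\zeta.$$
Let $h_0^2$ be the largest eigenvalue of $M'$, with unit eigenvector $p$. Let $W$ be spanned by the eigenvectors of $M'$ with eigenvalue larger than $d^{-1/2}$, so that $w:=\dim W\le\sqrt d$. With $\ell=\E|P_WX|^2$, we have
$$\tr(MM')\le h_0^2\,\ell+d^{-1/2}.$$
The determinant of $M$ is at most the product of the determinants of its diagonal blocks on $W$ and $W^\perp$. Hence $\det M\le((1-\ell)/(d-w))^{d-w}$, and~\eqref{eq:maxent} gives $r(A')^2\le1-\ell+o(1)$.

Put $h=\sqrt{(h_0^2-\zeta)_+}$. We have shown that
$$\rho(A)\rho(B)\le|t|+h\sqrt{1-\rho(A)^2}+C\sqrt\zeta.$$
As $\E(Y\cdot p)^2=h_0^2$ and $|Y\cdot p|\le1$, we have $|Y\cdot p|\ge h$ with probability at least $\zeta$. Changing the sign of $p$ if needed and using (c), we conclude that $\sigma(B\cap\{y\cdot p\ge h\})\ge\frac\zeta2e^{-\zeta n}\sigma(B)$.\qed

\section{The Santal\'o point and proof of Theorem~\ref{t:cap}}\label{sec:cap}

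In this section $n$ is large, and $A\subset\s^{n-1}$ satisfies $0\notin A\cdot A$ and $\sigma(A)\ge\sigma(D_p)$. We must show that $A$ is a double cap up to a null set. We may assume that $A$ is Borel and, replacing it with $A\cup(-A)$, that it is symmetric. We put $m=n-1$. The number $s_0\in(0,1/20]$ is an absolute constant, to be fixed in Section~\ref{ss:end}.

\subsection{Levels}

Given a pole $p$, let $\Omega\simeq\s^{m-1}$ be the unit sphere of $p^\perp$. We parametrize the hemisphere around $p$ by
$$x=\frac{p+e^s\omega}{\sqrt{1+e^{2s}}},\qquad(s,\omega)\in\R\times\Omega,$$
and call $s=s_p(x)=s_p(-x)$ the \emph{level} of $x$. The double cap $D_p$ corresponds to $s<0$. We identify $A$ with a subset of $\R\times\Omega$, write $A_s\subset\Omega$ for its slices, and put $\alpha(s)=\sigma(A_s)$. Then
$$\sigma(A)=Z\int_\R\alpha(s)w(s)\,ds,\qquad w(s)=e^{(m-1)s/2}(\cosh s)^{-(m+1)/2},$$
where $Z=2^{-n/2}e^{o(n)}$ depends only on $n$. The absence of orthogonal pairs reads
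\begin{equation}\label{eq:forb}
-e^{-s-s'}\notin A_s\cdot A_{s'},\qquad\forall s,s'\in\R.
\end{equation}
Since $w(s)=2^{(m+1)/2}e^{ms}(1+e^{2s})^{-(m+1)/2}$ and $2/(1+e^{2s})\le e^{-s}$, we also have
\begin{equation}\label{eq:wfar}
w(s)\,(e^{-s}+o(1))^m\le e^{-s/2}(e^{-s/2}+o(1))^m,\qquad s\ge0.
\end{equation}

Near $s=0$, the weight $w$ behaves like $e^{ms/2}$. On the other hand, Lebesgue measure in the variable $e^s\omega$, which is what~\eqref{eq:BS} controls after centering, has weight $e^{ms}$. This factor of two will pay for all the errors. We shall work with the intermediate weight $e^{2ms/3}$.

High levels are controlled by the next fact, whose second part uses the classical device of random rotations~\cite{Ste}.

\begin{fact}\label{f:expand}
Let $E,F\subset\Omega$ be Borel sets and $\lambda\notin E\cdot F$. If $\sigma(F)\ge e^{-o(m)}$, then $\sigma(E)\le(|\lambda|+o(1))^m$. If $\sigma(F)\ge1/2$ and $|\lambda|\le e^{-s_0/2}$, then
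$$\sigma(E)\le8\,(1-\sigma(F))\,(|\lambda|+o(1))^m.$$
\end{fact}

\begin{proof}
The first claim is Corollary~\ref{c:two} with $\rho(F)=1-o(1)$. For the second, take $\kappa\in(0,1/2]$ with $\kappa\ge1-\sigma(F)$, and let $R_1,\dots,R_N$ be independent uniform rotations, where $N=\lfloor1/(2\kappa)\rfloor\ge1/(4\kappa)$. The set $\bigcap R_iF$ has measure at least $1/2$, and $\lambda$ is not a scalar product between this set and $\bigcup R_iE$. So the latter set always has measure at most $\delta=(|\lambda|+o(1))^m\le1/2$. Taking expectations gives $1-(1-\sigma(E))^N\le\delta$, whence $N\sigma(E)\le2\delta$.
\end{proof}

\subsection{Choice of the pole}

As in~\cite{CFL}, the center is defined by a minimization problem whose critical point equation says that a barycenter vanishes. We think of the pole below as a Santal\'o point of $A$.

\begin{prop}\label{p:pole}
The pole $p$ can be chosen so that
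\begin{equation}\label{eq:bar}
\int_{-s_0}^{s_0}\int_{A_s}e^{2(m+1)s/3}\,\omega\,d\sigma(\omega)\,ds=0,
\end{equation}
and so that $\alpha(s_1)\ge e^{-o(m)}$ for some $s_1=o(1)$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{t:one} with $B=A$ and $t=0$. As $\rho(A)^2\ge1/2-o(1)$, it yields a vector $p_0$ and a number $h\ge1/\sqrt2-o(1)$ such that $A\cap\{x\cdot p_0\ge h\}$ has measure at least $2^{-n/2}e^{-o(n)}$. By~\eqref{eq:caps}, the same lower bound holds for
$$A^\sharp=\{x\in A\;;\;|x\cdot p_0-1/\sqrt2|\le o(1)\},$$
for a suitable choice of the term $o(1)$.

Let $p=\cos\gamma\,p_0+\sin\gamma\,p_1$, where $p_1\perp p_0$ is a unit vector and $0\le\gamma\le\pi/4$. The whole band that defines $A^\sharp$ has measure $2^{-n/2}e^{o(n)}$. So, by~\eqref{eq:caps} applied in $p_0^\perp$, half of $A^\sharp$ satisfies $|x\cdot p_1|\le o(1)$. For these points,
\begin{equation}\label{eq:level}
s_p(x)=s(\gamma)+o(1),\qquad\text{where }s(\gamma)=\tfrac12\log(1+2\tan^2\gamma).
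\end{equation}
In particular, every pole with $\gamma=o(1)$ has a level $s_1=o(1)$ with $\alpha(s_1)\ge e^{-o(m)}$.

Let $\Psi$ be the Lipschitz function that vanishes on $(-\infty,-s_0]$ and has derivative
$$\Psi'(s)=\frac{e^{2(m+1)s/3}}{2w(s)\cosh s}\,1_{|s|\le s_0}.$$
Put $\chi(s)=s/6+\frac12\log\cosh s$. On $[-s_0,s_0]$ we have $0<\chi'<1/2$ and $\Psi'=e^{m\chi+O(1)}$. Thus $\Psi=e^{m\chi+o(m)}$ on $[-s_0/2,s_0]$. Consider
$$\mathcal J(p)=\frac1Z\int_A\Psi(s_p(x))\,d\sigma(x)=\int_\R\Psi(s)\alpha(s)w(s)\,ds .$$
For the pole $p_0$, Fact~\ref{f:expand} and~\eqref{eq:forb} give $\alpha(s)\le(e^{-s}+o(1))^m$ for $s\ge0$. We also have $\Psi(s)\le e^{m\min(s_+,s_0)/2+o(m)}$ for all $s$. Using~\eqref{eq:wfar} and $\int_{-\infty}^0w\le1$, we find $\mathcal J(p_0)\le e^{o(m)}$.

Define $\gamma_0$ by $s(\gamma_0)=s_0/2$. For $\gamma\le\gamma_0$, \eqref{eq:level} gives $\mathcal J(p)\ge e^{m\chi(s(\gamma))-o(m)}$. Hence a minimizer $p$ of $\mathcal J$ over the cap $\{\gamma\le\gamma_0\}$ has $\gamma=o(1)$, and it is an interior point of this cap. When the pole moves in a direction $\xi\perp p$, the level of the point $(s,\omega)$ has derivative $-2\cosh s\;\omega\cdot\xi$. The levels $\pm s_0$ are null sets, so we may differentiate under the integral sign. The equation $\nabla\mathcal J(p)=0$ is then exactly~\eqref{eq:bar}.
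\end{proof}

This pole is fixed from now on.

\subsection{Dense points}

Our aim here is to show that, after discarding very few points, the missing value in~\eqref{eq:forb} becomes an inequality. For $\omega\in\Omega$ and $u\in(0,1)$, let
$$\Omega(\omega,u)=\{\xi\in\Omega\;;\;\xi\cdot\omega=1-u\}.$$
Let $T_uf(\omega)$ be the mean of $f$ on this sphere. The operators $T_u$ are self-adjoint contractions of $L^2(\Omega)$. We need a local form of Corollary~\ref{c:two}.

\begin{lem}\label{l:local}
There are absolute constants $c,t_0>0$ such that the following holds for large $m$, with $\eta=e^{-cm}$. Let $0<t\le t_0$, $u,u'\in[t/3,3t]$, and $\omega,\omega'\in\Omega$ with $v:=1-\omega\cdot\omega'\le11t$. Let $E\subset\Omega(\omega,u)$ and $F\subset\Omega(\omega',u')$ be Borel sets of relative measure at least $\eta$. Then $e^{-\Delta}\in E\cdot F$ whenever
$$|\Delta-v-u-u'|\le1.8\sqrt{uu'}.$$
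\end{lem}

\begin{proof}
Let $\eps$ be a small absolute constant and let $c=\eps^2/4$. Let $\Pi$ be a two-dimensional subspace containing $\omega$ and $\omega'$, and let $\nu\in\Pi$ be a unit vector orthogonal to $\omega$. The points of $\Omega(\omega,u)$ are
$$\xi=(1-u)\omega+\sqrt{u(2-u)}\,\big(z\nu+\sqrt{1-z^2}\,\vartheta\big),$$
where $|z|\le1$ and $\vartheta$ runs over the unit sphere $\s^{m-3}$ of $\Pi^\perp$. By~\eqref{eq:caps}, the points with $|z|>\eps$ have relative measure at most $\eta/2$. So we can fix $z$ with $|z|\le\eps$ such that the set $E'$ of those $\vartheta$ for which $\xi\in E$ has measure at least $\eta/2$. Define $\nu'$, $z'$ and $F'$ from $F$ in the same way.

Since $|\nu\cdot\omega'|$ and $|\nu'\cdot\omega|$ are at most $\sqrt{2v}$, we have
$$\xi\cdot\xi'=1-v-u-u'+O((\eps+t)t)+2\sqrt{uu'}\,(1+O(\eps+t))\,\vartheta\cdot\vartheta',$$
with error terms that do not depend on $\vartheta,\vartheta'$. Also $e^{-\Delta}=1-\Delta+O(t^2)$. If $\eps$ and $t_0$ are small, the equation $\xi\cdot\xi'=e^{-\Delta}$ therefore takes the form $\vartheta\cdot\vartheta'=\lambda$ with $|\lambda|\le0.95$. Moreover $\rho(E'),\rho(F')\ge0.99$. By Corollary~\ref{c:two}, a value missing from $E'\cdot F'$ has modulus at least $0.96-o(1)$. So $\lambda\in E'\cdot F'$.
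\end{proof}

We take $t_0\le10^{-3}$ and assume that $s_0\le t_0$. Write $|\cdot|$ for the measure $ds\,d\sigma$ on $\R\times\Omega$. Define $A^*$ by $A^*_s=-A_{-s}$. By~\eqref{eq:forb},
\begin{equation}\label{eq:forb2}
e^{s'-s}\notin A_s\cdot A^*_{s'},\qquad\forall s,s'\in\R.
\end{equation}
In particular, $A$ and $A^*$ are disjoint. Let $U$ be the complement of their union, so that $\sigma(U_s)=1-\alpha(s)-\alpha(-s)$. Note that $U$ is a null set when $A=D_p$.

For $x=(s,\omega)$ and $S\subset\R\times\Omega$, put $d_S(x;\tau,u)=T_u1_{S_{s-\tau}}(\omega)$. Let
$$\Gamma_t=\{(\tau,u)\;;\;|\tau+u-2t|\le0.1\,t,\ \ 0.9\,t\le u\le2.1\,t\}.$$
We say that $x$ is \emph{dense at scale $t$} if the mean of $d_A(x;\cdot)$ over $\Gamma_t$ is at least $\eta$. We use the scales $t_k=2^{-k}s_0$, $k\ge0$. Split
$$A\cap\{|s|\le s_0\}=\mathcal G\sqcup\mathcal B,$$
where $\mathcal G$ consists of the points that are dense at every scale $t_k$.

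\begin{fact}\label{f:good}
If $(s,\omega)$ and $(s',\omega')$ belong to $\mathcal G$, then $-\omega\cdot\omega'\le e^{-2(s+s')/3}$.
\end{fact}

\begin{proof}
Assume the contrary, and put $S=s+s'$ and $v=1+\omega\cdot\omega'$. Then $0\le v<2S/3$. Since $0<S-v\le2s_0$, there is a scale $t=t_k$ with $\frac83t\le S-v\le\frac{16}3t$. For this scale, $v\le2(S-v)\le11t$.

By density, there are $(\tau,u),(\tau',u')\in\Gamma_t$ such that $A_{s-\tau}$ has relative measure at least $\eta$ in $\Omega(\omega,u)$, and $-A_{s'-\tau'}$ has relative measure at least $\eta$ in $\Omega(-\omega',u')$. With $\Delta=S-\tau-\tau'$, we have
$$|\Delta-v-u-u'|\le|S-v-4t|+0.2\,t\le1.54\,t\le1.8\sqrt{uu'}.$$
Lemma~\ref{l:local} gives $-e^{-\Delta}\in A_{s-\tau}\cdot A_{s'-\tau'}$, which contradicts~\eqref{eq:forb}.
\end{proof}

The points of $\mathcal B$ may fail to be dense at very different scales. The classical covering lemmas would lose a factor exponential in $m$, so we use a $TT^*$ argument instead.

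\begin{prop}\label{p:bad}
There is an absolute constant $c_1>0$, independent of $s_0$, such that
$$|\mathcal B|\le e^{-c_1m}\,|U\cap\{|s|\le3s_0\}|.$$
\end{prop}

\begin{proof}
As $t\to0$, the mean of $d_A(\cdot\,;\tau,u)$ over $\Gamma_t$ tends to $1_A$ in $L^2_{\rm loc}$. It thus converges almost everywhere along a subsequence of the $t_k$, and almost every point of $A$ is dense at infinitely many scales. So, up to a null set, $\mathcal B$ is a disjoint union of Borel sets $\mathcal B_k$, where the points of $\mathcal B_k$ are dense at scale $t_{k+1}$ but not at scale $t_k$.

Let $Q_k=[t_k,1.01\,t_k]^2\subset\Gamma_{t_k}$. Define the Markov operator
$$\mathcal K_kf(s,\omega)=\E\;T_uf(s-\tau,\cdot)(\omega),\qquad(\tau,u)\text{ uniform on }Q_k.$$
The ratio of the areas of $\Gamma_{t_k}$ and $Q_k$ is an absolute constant. We prove two estimates for $x=(s,\omega)\in\mathcal B_k$, writing $t=t_k$.

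\emph{First estimate: $\mathcal K_k1_U(x)\ge1/2$.} Since $x$ is not dense at scale $t$, we have $\mathcal K_k1_A(x)\le C\eta$. Since it is dense at scale $t/2$, there is $(\tau_1,u_1)\in\Gamma_{t/2}$ with $d_A(x;\tau_1,u_1)\ge\eta$. For $(\tau,u)\in Q_k$ and $\Delta=\tau-\tau_1$,
$$|\Delta-u-u_1|\le|\tau-u|+|\tau_1+u_1|\le1.06\,t\le1.8\sqrt{uu_1},$$
because $uu_1\ge0.45\,t^2$. Lemma~\ref{l:local} with $\omega'=\omega$, together with~\eqref{eq:forb2}, forces $d_{A^*}(x;\tau,u)<\eta$. Hence $\mathcal K_k1_{A^*}(x)\le\eta$, and the estimate follows.

\emph{Second estimate: $\sum_{j\ge k}\mathcal K_k\mathcal K_j^*1_{\mathcal B_j}(x)\le Ce^{-c'm}$, for an absolute constant $c'>0$.} Let $(\tau,u)$ and $(\tau',u')$ be uniform on $Q_k$ and $Q_j$, and let $z$ be a coordinate of a uniform point of $\s^{m-2}$, all independent. By the spherical law of cosines,
$$\mathcal K_k\mathcal K_j^*1_{\mathcal B_j}(x)=\E\;d_{\mathcal B_j}(x;\tau'',u''),$$
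where
$$\tau''=\tau-\tau',\qquad u''=u+u'-uu'-z\sqrt{u(2-u)\,u'(2-u')}.$$
Call $z$ \emph{regular} if $|z|\sqrt{t_j/t}\le0.01$. This always holds when $j\ge k+14$. For the other $j$, it fails with probability at most $2e^{-10^{-5}m}$, by~\eqref{eq:caps}.

For regular $z$ we have $|u''-u-u'|\le0.03\,t$. Since $|u'-\tau'|\le0.01\,t$, this implies $(\tau'',u'')\in\Gamma_t$. We also have $\partial u''/\partial u\ge1/2$. So, conditionally on $(\tau',u')$ and on a regular $z$, the pair $(\tau'',u'')$ has a density supported in $\Gamma_t$ and bounded by $2/\mathrm{area}(Q_k)$. The sets $\mathcal B_j$ are disjoint subsets of $A$. Summing over $j$, we get
$$\sum_{j\ge k}\mathcal K_k\mathcal K_j^*1_{\mathcal B_j}(x)\le\frac2{\mathrm{area}(Q_k)}\int_{\Gamma_t}d_A(x;\cdot)+28\,e^{-10^{-5}m}\le C\eta+28\,e^{-10^{-5}m}.$$

\emph{Conclusion.} Let $g=\sum_{k\le N}\mathcal K_k^*1_{\mathcal B_k}$ and $b=\sum_{k\le N}|\mathcal B_k|$. The function $g$ is supported in $\{|s|\le3s_0\}$. The first estimate gives $\int_Ug\ge b/2$, and the second gives
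$$\int g^2\le2\sum_{k\le N}\int_{\mathcal B_k}\sum_{j\ge k}\mathcal K_k\mathcal K_j^*1_{\mathcal B_j}\le Ce^{-c'm}\,b.$$
By the Cauchy-Schwarz inequality, $b\le Ce^{-c'm}|U\cap\{|s|\le3s_0\}|$. We let $N\to\infty$ and take $c_1=c'/2$.
\end{proof}

\subsection{Use of the Blaschke-Santal\'o inequality}

Set $\beta(s)=\alpha(s)-1_{s<0}$. Note that $s\beta(s)\ge0$ for all $s$.

\begin{prop}\label{p:sant}
We have $\displaystyle\int_{-s_0}^{s_0}e^{2ms/3}\beta(s)\,ds\le e^{ms_0}\,|\mathcal B|$.
\end{prop}

\begin{proof}
In $p^\perp\simeq\R^m$, consider the set
$$K=\{e^{2s/3}\omega\;;\;(s,\omega)\in\mathcal G\}\cup e^{-2s_0/3}B_2^m.$$
By Fact~\ref{f:good}, and because $K\subset e^{2s_0/3}B_2^m$, we have $-K\subset K^\circ$.

The set $K$ need not be convex, so we use a known projective argument, see~\cite{FGSZ}. Let $z$ be the Santal\'o point of the convex body $K^\circ$. Since $K\supset\frac12B_2^m$, we have $|z|\le2$. The map $y\mapsto y/(1-z\cdot y)$ is injective on $K$ and sends it into $(K^\circ-z)^\circ$. Its Jacobian is $(1-z\cdot y)^{-(m+1)}\ge1+(m+1)z\cdot y$. Therefore
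$$\vol((K^\circ-z)^\circ)\ge\vol(K)-2(m+1)\Big|\int_Ky\,dy\Big|.$$
Also $\vol(K^\circ)\ge\vol(K)$. So~\eqref{eq:BS} yields
\begin{equation}\label{eq:K}
\vol(K)-\vol(B_2^m)\le2(m+1)\Big|\int_Ky\,dy\Big|.
\end{equation}

In the coordinates $y=e^{2s/3}\omega$, Lebesgue measure is $\frac23m\vol(B_2^m)\,e^{2ms/3}ds\,d\sigma$. By the centering~\eqref{eq:bar}, only the removal of $\mathcal B$ contributes to $\int_Ky\,dy$. Thus~\eqref{eq:K} becomes
$$\int_{-s_0}^{s_0}e^{2ms/3}\beta\,ds-\int_{\mathcal B}e^{2ms/3}\,ds\,d\sigma\le2(m+1)\Big|\int_{\mathcal B}e^{2(m+1)s/3}\,\omega\,ds\,d\sigma\Big|.$$
Since $|s|\le s_0$ on $\mathcal B$, the result follows for large $m$.
\end{proof}

\subsection{End of the proof}\label{ss:end}

We now fix $s_0=\min(t_0,c_1/4)$, and we put $\theta=e^{-ms_0}$. Our assumption $\sigma(A)\ge\sigma(D_p)$ means that $\int_\R w\beta\ge0$. We compare $w$ with a mixture of two weights by setting
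$$\varphi(s)=(1-\theta)e^{2ms/3}+\theta-w(s).$$

\begin{fact}\label{f:weights}
We have $s\varphi(s)>0$ for $0<|s|\le s_0$. Moreover $|\varphi|\ge1/C$ on $[-2/m,-1/m]$.
\end{fact}

\begin{proof}
For $s>0$, convexity gives $(1-\theta)e^{2ms/3}+\theta\ge e^{2(1-\theta)ms/3}>e^{ms/2}\ge w(s)$. For negative $s$ we use
\begin{equation}\label{eq:wlow}
w(s)\ge e^{ms/2-ms^2/2}\ge e^{0.6\,ms},\qquad-0.2\le s\le0.
\end{equation}
With $y=e^{2ms/3}\in[\theta^{2/3},1)$, this gives $-\varphi(s)\ge y^{0.9}-(1-\theta)y-\theta$. The right-hand side is concave in $y$, vanishes at $y=1$, and is positive at $y=\theta^{2/3}$ when $\theta$ is small. So it is positive on $[\theta^{2/3},1)$. It is at least $y^{0.9}-y-\theta$, which gives the second claim.
\end{proof}

Introduce the nonnegative quantities
\begin{align*}
\Lambda&=\int_{-\infty}^{-s_0}w|\beta|,&\Phi&=\int_{s_0}^\infty w\beta,\\
Q&=\int_{-s_0}^{s_0}|\varphi\beta|,&V&=|U\cap\{0\le s\le s_0\}|=-\int_{-s_0}^{s_0}\beta .
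\end{align*}
By Fact~\ref{f:weights}, $\varphi\beta\ge0$ on $[-s_0,s_0]$. Hence
\begin{equation}\label{eq:balance}
0\le\int_\R w\beta=(1-\theta)\int_{-s_0}^{s_0}e^{2ms/3}\beta\;+\;\Phi\;-\;(\Lambda+\theta V+Q).
\end{equation}
We bound the first two terms on the right by the last one.

The function $\sigma(U_s)$ is even, and it is at most $|\beta(s)|$ for $s<0$. So~\eqref{eq:wlow} gives
$$|U\cap\{|s|\le3s_0\}|\le2(V+e^{2ms_0}\Lambda).$$
By Propositions~\ref{p:sant} and~\ref{p:bad}, and because $c_1\ge4s_0$,
\begin{equation}\label{eq:near}
\int_{-s_0}^{s_0}e^{2ms/3}\beta\le2e^{-3ms_0}(V+e^{2ms_0}\Lambda)\le\tfrac12(\theta V+\Lambda).
\end{equation}

Next, let $s\ge s_0$ and $s'\in[-2/m,-1/m]$. We claim that
$$\alpha(s)\le8\,|\beta(s')|\,(e^{-s}+o(1))^m.$$
If $|\beta(s')|\le1/2$, this is the second part of Fact~\ref{f:expand}, with $E=A_s$ and $F=A_{s'}$. If $|\beta(s')|>1/2$, it follows from the first part, with $F=A_{s_1}$ and $s_1$ given by Proposition~\ref{p:pole}. Integrating in $s$ with the help of~\eqref{eq:wfar}, we get $\Phi\le e^{-ms_0/3}|\beta(s')|$. We average over $s'$ and use Fact~\ref{f:weights}:
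\begin{equation}\label{eq:far}
\Phi\le Cm\,e^{-ms_0/3}\,Q\le\tfrac12Q.
\end{equation}

Inserting~\eqref{eq:near} and~\eqref{eq:far} into~\eqref{eq:balance}, we obtain $\Lambda+\theta V+Q\le0$. Thus $\Lambda=Q=0$, and then $\Phi=0$ by~\eqref{eq:far}. This means that $\beta=0$ almost everywhere, that is, $A=D_p$ up to a null set. Theorem~\ref{t:cap} is proved.\qed

\section{Applications and open questions}\label{sec:app}

\subsection{Proof of Corollary~\ref{c:app}}

For Borsuk's problem we use the tensor construction of Kahn and Kalai~\cite{KK}; its link with the double cap conjecture is discussed in~\cite{Kal}. The map $x\mapsto xx^T$ sends $\s^{n-1}$ into an affine space of dimension $n(n+1)/2-1$, and
$$\|xx^T-yy^T\|^2=2-2(x\cdot y)^2.$$
The diameter of the image is therefore attained exactly at orthogonal pairs. A part of smaller diameter may be taken closed, and its preimage is then a closed set without orthogonal pairs. By Theorem~\ref{t:cap} and~\eqref{eq:caps}, at least $2^{(n-3)/2}$ parts are needed. Taking the largest $n$ with $n(n+1)/2-1\le d$ gives the first claim.

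If a measurable set $S\subset\R^n$ avoids the distance one, then its trace on any sphere of radius $1/\sqrt2$ has no orthogonal pair with respect to the center. By averaging over the centers, the upper density of $S$ is at most $\sigma(D_p)\le2^{-(n-3)/2}$.\qed

\subsection{Open questions}

The main remaining problem is the double cap conjecture in small dimensions, starting with $n=3$. Our argument relies on concentration of measure at several places, and it gives no information there.

It is also natural to forbid a value $t\neq0$. For $t\le0$, Corollary~\ref{c:two} shows that a set with $t\notin A\cdot A$ satisfies $\rho(A)^2\le(1-t)/2+o(1)$. This is the value attained by a cap of diameter $\arccos t$. We expect that the method of Section~\ref{sec:cap} can be adapted to show that this cap is exactly optimal when $t\in(-1,0)$ is fixed and $n$ is large, but we have not done so. For $t>0$, our bound does not match the cap, and we do not know the correct exponential rate.

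\end{document}
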